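\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\dv}{div}
\def\RR{{\mathbb R}}
\def\Nb{\overline{N}}

\begin{document}

\title{Static Einstein Metrics, Harmonic Forms,\\ and the Horowitz--Myers Soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every horizon-free, conformally compact solution of the static vacuum Einstein equations in $3+1$ dimensions, with negative cosmological constant and flat conformal infinity, is a Horowitz--Myers soliton. No convexity at infinity is assumed, and nothing is assumed about the mass, the topology of the interior, or spatial symmetries. The proof uses a weighted harmonic form to show that the associated Riemannian Einstein metric is conformally K\"ahler.
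\end{abstract}

\section{Introduction}

A basic question about the Einstein equations with negative cosmological constant is to find all static solutions with a given geometry at infinity. Let $\Nb$ be a smooth compact connected oriented $3$-manifold, with interior $N$ and non-empty boundary $\Sigma$. A smooth metric $k$ and a smooth function $V>0$ on $N$ solve the {\em static vacuum equations} if $-V^2dt^2+k$ is Einstein with Einstein constant $-3$. Equivalently, the Riemannian metric
$$h=V^2dt^2+k$$
on $\RR\times N$ has Ricci tensor $-3h$. We call $(N,k,V)$ a {\em static soliton} if, in addition, $u=1/V$ extends to a smooth defining function for $\Sigma$, and the {\em optical metric}
$$g=u^2k$$
extends to a $C^2$ metric on $\Nb$. In particular, a soliton has no horizons. The metric $\gamma$ which $g$ induces on $\Sigma$ is the {\em conformal infinity}, and the conformal boundary of the space-time is $(\RR\times\Sigma,-dt^2+\gamma)$.

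When $\gamma$ is a round sphere, the only static soliton is anti-de Sitter space \cite{bgh,qing,wang}. When $\gamma$ is a flat torus $\RR^2/L$, Horowitz and Myers \cite{hm} singled out the following examples. Choose a primitive vector $v\in L$, and Euclidean coordinates $(x,y)$ in which $v=(\ell,0)$, $\ell>0$. Put $a=4\pi/3\ell$, and set
\begin{equation}\label{model}
k=\frac{d\rho^2}{\rho^2-a^3/\rho}+\Big(\rho^2-\frac{a^3}{\rho}\Big)dx^2+\rho^2dy^2,\qquad V=\rho
\end{equation}
on $(a,\infty)\times\RR^2/L$. Adding a circle at $\rho=a$ produces a smooth static soliton $\mathcal S_v$ on a solid torus with meridian $v$. These {\em Horowitz--Myers solitons}, or AdS solitons, have negative mass, and were proposed in \cite{hm} as the ground states for toroidal boundary conditions.

Are there any other static solitons with flat conformal infinity? Galloway, Surya and Woolgar \cite{gsw1,gsw2} took up this problem, and proved uniqueness for solutions of negative mass which satisfy a convexity condition on the level sets of $V$ near infinity. That condition is a pointwise restriction on the subleading terms of the metric, which are not determined by $\gamma$. Anderson, Chru\'sciel and Delay \cite{acd} approached static uniqueness through a principle for extending isometries of the boundary to the interior, but it is not known under what hypotheses that principle is valid; see \cite[Remark 1.9]{hw}. More recently, Brendle and Hung \cite{bh1,bh2} proved the positive energy conjecture of \cite{hm}, together with its rigidity statement. Their work identifies the minimizers of the mass, but a static solution need only be a critical point. Our first result settles the problem in $3+1$ dimensions.

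\begin{main}\label{A}
Let $(N,k,V)$ be a static soliton whose conformal infinity $(\Sigma,\gamma)$ is flat. Then $\Sigma$ is a single torus $\RR^2/L$, and there is a primitive $v\in L$ such that $(N,k,V)$ is isometric to $\mathcal S_v$, by an isometry which preserves $V$ and induces the identity on $\Sigma$.
\end{main}

The proof occupies \S\ref{body}. Its use of a harmonic form follows LeBrun's characterization \cite{leb} of the known Einstein metrics on Del Pezzo surfaces. There, topology provides a harmonic self-dual $2$-form $\omega$. After a conformal change, its Weitzenb\"ock formula is combined with the Bianchi identity for the self-dual Weyl curvature $W^+$, and integration shows that $\omega$ is a K\"ahler form, provided that $W^+(\omega,\omega)>0$. A related use of harmonic forms appears in earlier work of Gursky \cite{gur}.

Our argument can be put in a similar form on the conformal rescaling $dt^2+g$ of $h$, with two differences. First, $\omega$ is built from a $1$-form on $N$ which is harmonic for the measure $u^2d\mu_g$. Second, we cannot assume anything about the sign of $W^+(\omega,\omega)$, or even that $\omega$ is nowhere zero. We use instead the scalar curvature $s$ of $g$, which the boundary condition forces to be positive. For the measure $u^2d\mu_g$, the Bianchi identity becomes an equation for $s/u$, and this equation completes the curvature term of the Weitzenb\"ock formula to a perfect square.

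Let us regard two static solitons with the same conformal infinity as equivalent if they are related by an isometry as in Theorem \ref{A}. The Dirichlet problem with flat boundary data then has a complete answer.

\begin{main}\label{B}
Let $\Nb$ be a compact connected oriented $3$-manifold, and let $\gamma$ be a flat metric on its non-empty boundary. If $\Nb$ is a solid torus, then up to equivalence it carries exactly one static soliton with conformal infinity $\gamma$. Otherwise, it carries none.
\end{main}
\begin{proof}
By Theorem \ref{A}, any such soliton is equivalent to some $\mathcal S_v$, so $\Nb$ must be a solid torus. The vector $v$ generates the kernel of $H_1(\Sigma)\to H_1(\Nb)$, and so is determined up to sign. Since $\mathcal S_{-v}=\mathcal S_v$, this gives uniqueness. For existence, recall that a diffeomorphism between the boundaries of two solid tori extends to their interiors whenever it matches the meridians.
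\end{proof}

The companion problem for black holes was solved by Harvie and Wang \cite[Theorem 1.8]{hw}. They showed that a static system with a flat torus at infinity, in the sense of \cite[Definition 1.1]{hw}, is a toroidal Kottler metric if its horizon is non-empty and has no spherical component. Theorem \ref{A} supplies the case of empty horizon, and so yields:

\begin{cor}
Consider a static vacuum solution with a flat torus at infinity, which is either a static soliton or a static system with non-degenerate horizon in the sense of \cite{hw}. If no horizon component is a sphere, then it is a Horowitz--Myers soliton or a toroidal Kottler black hole.
\end{cor}

\section{Harmonic Forms and the Optical Metric}\label{body}

Let $(N,k,V)$ be a static soliton. All norms and differential operators in this section refer to $g$. We write $r$, $\mathring r$ and $s$ for its Ricci tensor, trace-free Ricci tensor and scalar curvature, and $K$ for the Gauss curvature of $\gamma$. Our Laplacian is $\Delta=\dv\nabla$, and we use $g$ to identify vectors with $1$-forms.

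The Einstein metric is $h=u^{-2}\hat g$, where $\hat g=dt^2+g$. By the conformal transformation law for the Ricci tensor, the Einstein equation says that
$$r+2\frac{\nabla^2u}{u}+\Big(\frac{\Delta u}{u}-3\frac{|du|^2}{u^2}\Big)\hat g=-\frac{3}{u^2}\,\hat g .$$
The $dt^2$ component gives $u\Delta u=3(|du|^2-1)$. The remaining components, and their trace, then give
\begin{equation}\label{static}
\nabla^2u=-\frac u2\,r,\qquad \Delta u=-\frac{us}{2},\qquad u^2s=6\,(1-|du|^2).
\end{equation}

A $1$-form $\theta$ on $N$ determines a self-dual $2$-form
$$\omega=dt\wedge\theta+\star_g\theta$$
on $(\RR\times N,\hat g)$, with $|\omega|^2=2|\theta|^2$. Under this correspondence, the self-dual Weyl curvature of the product metric $\hat g$ is the endomorphism $-\frac12\mathring r$. Thus
\begin{equation}\label{dict}
|W^+|^2=\frac14|\mathring r|^2,\qquad W^+(\omega,\omega)=-\mathring r(\theta,\theta).
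\end{equation}

Our first lemma is a version of a standard maximum principle for static metrics; compare \cite{bgh,cs,qing}.

\begin{lem}\label{scalar}
We have $\Delta s=-12|W^+|^2$ on $N$. The boundary $\Sigma$ is totally geodesic, and $s=6K$ along it. If $K\geq0$, then $s>0$ on $N$.
\end{lem}
\begin{proof}
Differentiating the last equation of \eqref{static}, and using the first, we get
\begin{equation}\label{bianchi}
u\,ds=6\,\mathring r(\nabla u,\cdot).
\end{equation}
Since $\dv\mathring r=\frac16ds$, the divergence of \eqref{bianchi} is
$$u\Delta s+\langle du,ds\rangle=\langle ds,du\rangle+6\langle\mathring r,\nabla^2u\rangle
=\langle ds,du\rangle-3u|\mathring r|^2 .$$
Hence $\Delta s=-3|\mathring r|^2=-12|W^+|^2$.

Because $g$ is $C^2$ on $\Nb$, equations \eqref{static} hold up to the boundary. So $|du|=1$ and $\nabla^2u=0$ along $\Sigma$, and $\Sigma$ is totally geodesic. Near $\Sigma$, put $n=\nabla u/|\nabla u|$, and parametrize the gradient lines of $u$ by $u$. Along such a line,
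$$\frac{d}{du}\big(1-|du|^2\big)=-2\nabla^2u(n,n)=u\,r(n,n).$$
Integrating from $\Sigma$, and comparing with \eqref{static}, we see that $s=3r(n,n)$ on $\Sigma$. The Gauss equation $s-2r(n,n)=2K$ now gives $s=6K$.

If $K\geq0$, the superharmonic function $s$ is non-negative on $\Sigma$, and so is either positive on $N$ or identically zero. But $s=6/u^2>0$ at a maximum of $u$.
\end{proof}

Equation \eqref{bianchi} says that $\dv(u^{-1}\mathring r)=0$. It is therefore a component of the conformally weighted Bianchi identity $\delta(fW^+)=0$ of \cite{leb}, with $f=1/u$.

We now introduce the weighted operators
$$\dv_*Y=u^{-2}\dv(u^2Y),\qquad \Delta_*=\dv_*\nabla,$$
and the function
$$P=\frac su .$$
Then $\Delta_*P=u^{-2}(u\Delta s-s\Delta u)$. Lemma \ref{scalar} and \eqref{static} thus show that, wherever $s\neq0$,
\begin{equation}\label{P}
\Delta_*P=\frac{12}{s}\Big(\frac{s^2}{24}-|W^+|^2\Big)P .
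\end{equation}
The expression in parentheses vanishes for any K\"ahler metric. To make use of this, we need a candidate for the K\"ahler form.

\begin{lem}\label{hodge}
If $b_1(N)\neq0$, there is a smooth, bounded $1$-form $\theta\not\equiv0$ on $(N,g)$ such that
\begin{equation}\label{harm}
d\theta=0,\qquad \dv_*\theta=0 .
\end{equation}
\end{lem}
\begin{proof}
We realize \eqref{harm} as the ordinary harmonic equation on a closed $5$-manifold. The flow of $\nabla u/|\nabla u|^2$ gives a $C^2$ collar $[0,\epsilon)\times\Sigma$ in which
$$g=(1+b)\,du^2+\gamma_u .$$
Here $b$ and $\gamma_u$ are $C^1$, and $b$ vanishes at $u=0$. Let $X$ be obtained from $\Nb\times S^2$ by collapsing $\{q\}\times S^2$ to a point for each $q\in\Sigma$. Near the collapsed set, use coordinates on $\Sigma$ together with $\xi=u\varsigma\in\RR^3$, where $\varsigma\in S^2$. This makes $X$ a closed connected $C^2$ manifold. In these coordinates, the metric $G=g+u^2g_{S^2}$ is
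$$G=|d\xi|^2+\gamma_{|\xi|}+b\,\frac{(\xi\cdot d\xi)^2}{|\xi|^2}.$$
Since $b$ is Lipschitz and vanishes at $\xi=0$, it follows that $G$ is a Lipschitz Riemannian metric on $X$. The projection $\pi:X\to\Nb$ is also Lipschitz.

Choose a smooth closed $1$-form $\theta_0$ on $\Nb$ which is not exact. By the Poincar\'e inequality, the functional
$$\psi\longmapsto\int_X|\pi^*\theta_0+d\psi|_G^2\,d\mu_G$$
has a unique minimizer among $H^1$ functions of mean zero. Locally, $\pi^*\theta_0+d\psi$ is the differential of an $H^1$ function which is weakly harmonic for $G$. Such a function is $C^{1,\alpha}$, because the coefficients of $G$ are Lipschitz \cite[\S8.11]{gt}. Hence $\pi^*\theta_0+d\psi$ is bounded.

By uniqueness, $\psi$ is invariant under rotations of $S^2$. Over $N$, our form is therefore the pull-back of a bounded closed form $\theta$ cohomologous to $\theta_0$. In particular, $\theta\not\equiv0$. Since $d\mu_G=u^2d\mu_g\,d\mu_{S^2}$, the Euler--Lagrange equation is $\dv_*\theta=0$, and $\theta$ is smooth by interior regularity.
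\end{proof}

Any solution of \eqref{harm} has $\dv\theta=-2\langle d\log u,\theta\rangle$. Substituting this in Bochner's formula gives the weighted formula of Bakry and \'Emery \cite{be},
$$\frac12\Delta_*|\theta|^2=|\nabla\theta|^2+\big(r-2\nabla^2\log u\big)(\theta,\theta).$$
By \eqref{static}, however, $r-2\nabla^2\log u=2r+2u^{-2}du\otimes du$. Using \eqref{dict}, we obtain
\begin{equation}\label{weitz}
\frac12\Delta_*|\theta|^2=|\nabla\theta|^2+\frac{2}{u^2}\langle du,\theta\rangle^2+\frac s3|\omega|^2-2W^+(\omega,\omega).
\end{equation}
The last two terms are those of the usual Weitzenb\"ock formula for self-dual $2$-forms. They will be combined with \eqref{P} by means of the next lemma, which plays the role of \cite[Lemma 2]{leb}.

\begin{lem}\label{algebra}
For any $1$-form $\theta$, the function
$$\mathcal A=4|W^+|^2|\omega|^2-2s\,W^+(\omega,\omega)+\frac{s^2}{6}|\omega|^2$$
is non-negative. At a point where $\theta\neq0$, it vanishes if and only if $r=\frac s2(g-\nu\otimes\nu)$, where $\nu=\theta/|\theta|$.
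\end{lem}
\begin{proof}
By \eqref{dict} and the identity $|\mathring r|^2=|r|^2-s^2/3$,
\begin{equation}\label{Aric}
\mathcal A=2s\,r(\theta,\theta)+(2|r|^2-s^2)|\theta|^2 .
\end{equation}
This is zero if $\theta=0$. Otherwise, expanding the square shows that it equals
$$2|\theta|^2\Big|r-\frac s2(g-\nu\otimes\nu)\Big|^2 . \qedhere$$
\end{proof}

Next we test the Weitzenb\"ock formula against the logarithmic derivative of the positive solution $P$ of \eqref{P}. This device is familiar from the theory of stable minimal surfaces \cite{fcs}.

\begin{prop}\label{identity}
Suppose that $s>0$ on $N$, and that $\theta$ satisfies \eqref{harm}. Set
$$p=d\log P,\qquad Y=\frac12d|\theta|^2-\frac23|\theta|^2p .$$
Then $\dv_*Y=Q$, where
\begin{equation}\label{Q}
Q=\frac13|\nabla\theta|^2+\frac23|\nabla\theta-p\otimes\theta|^2+\frac2{u^2}\langle du,\theta\rangle^2+\frac{\mathcal A}{s}\ \geq\ 0 .
\end{equation}
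Moreover, $|Y|^2\leq|\theta|^2Q$.
\end{prop}
\begin{proof}
We have $\dv_*p=\Delta_*P/P-|p|^2$. Equation \eqref{P} and the relation $|\omega|^2=2|\theta|^2$ therefore give
$$-\frac23\dv_*(|\theta|^2p)=-\frac43\langle\nabla\theta,p\otimes\theta\rangle+\frac23|p|^2|\theta|^2
-\frac s6|\omega|^2+\frac4s|W^+|^2|\omega|^2 .$$
Add this to \eqref{weitz}. The curvature terms add up to $\mathcal A/s$, and the terms involving $\nabla\theta$ or $p$ add up to the first two terms of \eqref{Q}.

For the last assertion, note that for any vector $e$,
$$Y(e)=\Big\langle\frac13\nabla_e\theta+\frac23\big(\nabla_e\theta-p(e)\theta\big),\ \theta\Big\rangle .$$
The Cauchy--Schwarz inequality and the convexity of the squared norm now show that $|Y|^2$ is at most $|\theta|^2$ times the sum of the first two terms of $Q$.
\end{proof}

This last estimate allows us to integrate without knowing how $P$ behaves near $\Sigma$.

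\begin{prop}\label{parallel}
Suppose that $K\geq0$ and $b_1(N)\neq0$. Then there are a parallel unit $1$-form $\theta$ on $(N,g)$ and a constant $a>0$ such that
$$\langle du,\theta\rangle=0,\qquad s=6a^3u,\qquad r=\frac s2(g-\theta\otimes\theta).$$
\end{prop}
\begin{proof}
Lemma \ref{scalar} gives $s>0$, so Proposition \ref{identity} applies to the form $\theta$ of Lemma \ref{hodge}. If $\eta\geq0$ is smooth with compact support in $N$, then
$$\int_N\eta^2Q\,u^2d\mu=-2\int_N\eta\langle d\eta,Y\rangle u^2d\mu
\leq2\int_N\eta\sqrt Q\,|d\eta||\theta|\,u^2d\mu ,$$
and hence
\begin{equation}\label{cutoff}
\int_N\eta^2Q\,u^2d\mu\leq4\int_N|d\eta|^2|\theta|^2u^2d\mu .
\end{equation}
Take $\eta=\chi(u/\epsilon)$, where $\chi\geq0$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Then $u|d\eta|$ is bounded independently of $\epsilon$, and is supported in $\{u\leq2\epsilon\}$. Since $\theta$ is bounded, the right side of \eqref{cutoff} is $O(\epsilon)$. Letting $\epsilon\to0$ shows that $Q\equiv0$.

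Each term of \eqref{Q} therefore vanishes. By the first, $\theta$ is parallel, and we may normalize it to have unit length. The second then gives $p=0$, so that $P$ is a positive constant $6a^3$. The third gives $\langle du,\theta\rangle=0$, and the fourth gives the formula for $r$, by Lemma \ref{algebra}.
\end{proof}

Thus $\hat g$ is K\"ahler, with K\"ahler form $\omega$, and $h$ is a constant multiple of $s^{-2}\hat g$. This is the form of conformally K\"ahler, Einstein metrics found by Derdzi\'nski \cite{derd}. In our case, the metric can be integrated explicitly.

\begin{thm}\label{rigid}
Let $(N,k,V)$ be a static soliton with $b_1(N)\neq0$ whose conformal infinity has $K\geq0$. Then $\Sigma$ is a single flat torus, and $(N,k,V)$ is equivalent to a Horowitz--Myers soliton.
\end{thm}
\begin{proof}
Put $F(u)=1-a^3u^3$. By Proposition \ref{parallel} and \eqref{static},
\begin{equation}\label{ode}
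|du|^2=F(u),\qquad \nabla^2u=\frac12F'(u)\,(g-\theta\otimes\theta).
\end{equation}
So the critical set of $u$ is $C=\{u=1/a\}$, and this is exactly the set where $u$ attains its maximum. The flow of $\nabla u/F$ identifies $\Nb-C$ with $[0,1/a)\times\Sigma$, and $g$ becomes $du^2/F+\gamma_u$, with $\gamma_0=\gamma$.

The form $\theta$ extends to $\Nb$ by parallel transport. It is closed and annihilates $\nabla u$, so it is the pull-back of a $1$-form on $\Sigma$. The latter is parallel and of unit length, since $\Sigma$ is totally geodesic. Each component of $(\Sigma,\gamma)$ is therefore a flat torus, with Euclidean coordinates $(x,y)$ in which $\theta=dy$. By \eqref{ode},
$$\frac{\partial}{\partial u}(\gamma_u-dy^2)=\frac{F'}{F}(\gamma_u-dy^2),$$
and consequently
\begin{equation}\label{normal}
g=\frac{du^2}{F}+F\,dx^2+dy^2\qquad\mbox{on }\Nb-C .
\end{equation}

Near any $q\in C$, the parallel form $\theta$ splits $g$ as the product of a surface $D$ and an interval. The function $u$ depends only on the $D$ factor, where by \eqref{ode} it has a non-degenerate maximum at $q$. Hence $C$ is a compact submanifold of codimension two. It follows that $\Nb-C$ is connected, and so is $\Sigma$. Write $\Sigma=\RR^2/L$.

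The level curves of $u|_D$ near $q$ are simple closed curves tangent to $\partial/\partial x$. Thus the $x$-lines of $\Sigma$ close up, and $L$ contains a primitive vector $v=(\ell,0)$ with $\ell>0$. By \eqref{normal}, the level curve at height $u$ has length $\ell\sqrt{F(u)}$. It is a geodesic circle in $D$ about $q$, of radius
$$\int_u^{1/a}\frac{dw}{\sqrt{F(w)}}=\frac{2\sqrt{F(u)}}{|F'(1/a)|}\,\big(1+o(1)\big)\qquad\mbox{as }u\to1/a .$$
Since $D$ is smooth at $q$, the ratio of length to radius tends to $2\pi$. Hence $\ell=4\pi/|F'(1/a)|=4\pi/3a$.

Setting $\rho=1/u$ in \eqref{normal}, we find that $k=u^{-2}g$ and $V$ are given by \eqref{model}. This identifies $N-C$ isometrically with the complement of the core circle in $\mathcal S_v$. Deleting a submanifold of codimension two does not change distances, so the isometry extends to the metric completions $N$ and $\mathcal S_v$. The extension is smooth by the Myers--Steenrod theorem. By construction, it preserves $V$ and induces the identity on $\Sigma$.
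\end{proof}

Theorem \ref{A} now follows. If $\gamma$ is flat, then every component of the oriented surface $\Sigma$ is a torus. Poincar\'e duality gives $b_1(N)\geq\frac12b_1(\Sigma)\geq1$, so Theorem \ref{rigid} applies.

\section{Solitons with Additional Flat Directions}

Self-dual forms appear in our statement of the identity \eqref{Q}, but the computation itself takes place on $N$. It therefore also applies in higher dimensions, when the time axis is replaced by a Minkowski space $\RR^{1,m-2}$. The conformal boundary is then $\RR^{1,m-2}\times T^2$, and we are classifying the horizon-free fillings which preserve the Poincar\'e symmetry of the first factor.

\begin{thm}\label{higher}
Let $m\geq2$, and let $(N^3,k,V)$ have a conformal compactification as in the Introduction, with $\gamma$ flat. Suppose that
$$h=V^2(dt_1^2+\cdots+dt_{m-1}^2)+k$$
has Ricci tensor $-(m+1)h$. Then $\Sigma$ is a single torus and $N$ is a solid torus. On the complement of its core circle, $V=\rho$ and
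$$k=\frac{d\rho^2}{\rho^2-a^{m+1}\rho^{1-m}}+(\rho^2-a^{m+1}\rho^{1-m})\,dx^2+\rho^2dy^2,
\qquad a=\frac{4\pi}{(m+1)\ell},$$
where $(x,y)$ are Euclidean coordinates on $\Sigma$ in which the meridian is $(\ell,0)$.
\end{thm}
\begin{proof}
We follow \S\ref{body}, recording the new constants. Equations \eqref{static} become
$$\nabla^2u=-\frac um\,r,\qquad\Delta u=-\frac{us}m,\qquad u^2s=m(m+1)(1-|du|^2).$$
Differentiating the last of these gives $u\,ds=2(m+1)\,r(\nabla u,\cdot)-2s\,du$. Taking the divergence, we get
$$\Delta s-\frac{m-2}{u}\langle du,ds\rangle=-\frac2m\big((m+1)|r|^2-s^2\big).$$
The right side is non-positive, because $3|r|^2\geq s^2$. The boundary computation of Lemma \ref{scalar} gives $s=(m+1)r(n,n)$ on $\Sigma$, so that $(m-1)s=2(m+1)K=0$ there. Since $s>0$ at a maximum of $u$, the strong maximum principle again shows that $s>0$ on $N$.

Now define $\dv_*$ and $\Delta_*$ using the weight $u^m$, and put $P=su^{1-m}$. The equations above give
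$$\Delta_*P=u^{-m}\big(u\Delta s-(m-2)\langle du,ds\rangle-(m-1)s\Delta u\big)
=\frac{m+1}{m}\,\frac{s^2-2|r|^2}{s}\,P .$$
The proof of Lemma \ref{hodge}, with $S^m$ in place of $S^2$, provides a bounded closed form $\theta\not\equiv0$ with $\dv_*\theta=0$. Since $r-m\nabla^2\log u=2r+mu^{-2}du\otimes du$, it satisfies
$$\frac12\Delta_*|\theta|^2=|\nabla\theta|^2+2r(\theta,\theta)+\frac m{u^2}\langle du,\theta\rangle^2 .$$
With $p=d\log P$ and $Y=\frac12d|\theta|^2-\frac m{m+1}|\theta|^2p$, we therefore have
$$\dv_*Y=\frac1{m+1}|\nabla\theta|^2+\frac m{m+1}|\nabla\theta-p\otimes\theta|^2+\frac m{u^2}\langle du,\theta\rangle^2+\frac{\mathcal A}s ,$$
where $\mathcal A\geq0$ is given by \eqref{Aric}. As before, $|Y|^2\leq|\theta|^2\dv_*Y$. The cut-off argument of Proposition \ref{parallel} now has error $O(\epsilon^{m-1})$, so every term on the right vanishes.

Thus $\theta$ is parallel and orthogonal to $du$, and $s=m(m+1)a^{m+1}u^{m-1}$ for some constant $a>0$. Normalizing $|\theta|=1$, we also have $r=\frac s2(g-\theta\otimes\theta)$. Hence \eqref{ode} holds with $F(u)=1-(au)^{m+1}$. The proof of Theorem \ref{rigid} now applies, and gives $\ell=4\pi/|F'(1/a)|=4\pi/((m+1)a)$.
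\end{proof}

We do not obtain uniqueness for static solutions in higher dimensions without these extra symmetries. Lemma \ref{algebra} depends on $N$ being three-dimensional, so that a single $1$-form accounts for the whole kernel of the Ricci tensor of the model.

\bigskip
\noindent{\sc Keywords:} static Einstein metric, AdS soliton, conformally compact, harmonic form, Weyl curvature, conformally K\"ahler.

\medskip
\noindent{\sc MSC classification:} 53C25 (Primary), 53C24, 53C55, 83C15.

\end{document}
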